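\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[round,authoryear]{natbib}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Estimating Tensor Norms from a Number of Entries\\ Independent of the Order}
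\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many entries of a tensor must be read in order to estimate its norm. For tensors with entries in $[-1,1]$, we give a nonadaptive sampling scheme that estimates the normalized spectral norm, the cut norm, or the injective $L_p$ norm for any $p\ge 2$, to additive error $\eps$ from $\poly(1/\eps)$ entries. The polynomial depends on neither the side lengths nor the order $k$ of the tensor. For small $k$, the spectral and cut norms require only $k^3/\eps^4$ entries up to logarithmic factors. The main tool is an inequality showing that each of these norms changes by at most $\eps$ when the modes are merged at random into $\poly(1/\eps)$ groups. This was previously known in the Euclidean case only. As an application, we estimate the distance from a bounded tensor to a nuclear norm ball, again with a sample size free of its order and dimensions.
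\end{abstract}

\section{Introduction}

Many questions about a multiway array ask how strongly it correlates with a product of one-dimensional factors. With factors of unit Euclidean length, the answer is the spectral norm, which determines the best rank-one approximation. With indicator factors it is the cut norm, which underlies weak regularity and dense constraint satisfaction \citep{FK99}. With sign factors it is the bias of a multiplayer XOR game with independent questions. A $k$th order $d\times\cdots\times d$ tensor has $d^k$ entries, so once $k$ is large it can only be inspected at a few positions. It is then natural to ask how many entries are needed to estimate these quantities.

For matrices with bounded entries, the dimension is known to be irrelevant. Improving on \citet{BDDMR24}, \citet{SW25} estimate the normalized eigenvalues to within $\eps$ from
\begin{equation}\label{eq:matrix}
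\tilde O(\eps^{-4})
\end{equation}
entries, where $\tilde O$ hides logarithmic factors. For tensors of a fixed order, sample sizes free of $d$ were obtained by \citet{FK99} and \citet{ADKK03} for the cut norm, and by \citet{HY17} for the low rank fitting error. In the last case the bound is exponential in a power of $1/\eps$. These methods read a random subtensor, whose size is exponential in $k$. The subsampled games of \citet{AIM14} also grow with the number of players, and entrywise sparsifiers \citep{NDT15,ZZ26} grow with $d$.

Guarantees free of $k$ have been more limited. Four entries suffice to test whether a sign tensor has rank one \citep{DG19}, but such a test determines the distance to rank one only up to a constant factor. When the correlation is small, \citet{BKLM24} show that passing a four-entry test implies correlation with a product times a low degree function, and not with a product alone. For sign factors and $d=2$, the norm is the largest Fourier coefficient, which can be estimated with a constant number of queries \citep[see, e.g.,][]{HL13}. The closest result is quantum. \citet{BHN26} recently showed that the overlap of a state with the nearest product state can be tested from a number of copies that does not depend on the number of sites. Their tester measures several copies jointly and concerns the Euclidean norm. To our knowledge, it has remained open whether the spectral norm or the cut norm of a tensor can be estimated from a number of \emph{entries} that depends on $\eps$ alone.

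We show that they can, and that polynomially many entries are enough. For the normalized spectral norm we read
\begin{equation}\label{eq:spec}
\tilde O\big(\min\{k^3\eps^{-4},\ \eps^{-16}\}\big)
\end{equation}
entries, and for the cut norm and the bias of an XOR game we read
\begin{equation}\label{eq:cut}
\tilde O\big(\min\{k^3\eps^{-4},\ \eps^{-34}\}\big).
\end{equation}
The hidden constants are absolute. A similar bound holds for every injective $L_p$ norm with $2<p<\infty$. Thus the matrix rate \eqref{eq:matrix} extends to every fixed order, and the cost stops growing once the order exceeds a power of $1/\eps$.

Our scheme first lowers the order by merging modes at random. The idea of grouping the modes, and the fact that grouping nearly preserves the Euclidean norm, are due to \citet{BHN26}. For the other norms the Euclidean rate is false, and a different argument is needed. We show that every good product lies near one of a few reference products, and that relative to a reference, the gain from merging two weakly influential modes is of third order. This is small enough to be summed over arbitrarily many merges.

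The same approach estimates how well a tensor can be approximated by a mixture of products. In particular, for bounded tensors it decides weak membership in a nuclear norm ball from $\poly(1/\eps)$ entries. The recent algorithm of \citet{BM26} for this problem reads the whole tensor.

Section~\ref{sec:norm} describes the estimator and the merging inequality, and Section~\ref{sec:lowrank} treats approximation by mixtures. Section~\ref{sec:proof} contains the proofs, apart from two sampling lemmas that are proved in the Appendix.

\section{Norm Estimation via Mode Merging}\label{sec:norm}

Every finite set carries the uniform probability measure, and all inner products and norms are normalized accordingly: $\ip{u}{v}=\EE[uv]$ and $\|u\|_p=(\EE|u|^p)^{1/p}$. We regard $\bA\in\RR^{d_1\times\cdots\times d_k}$ as a function on $[d_1]\times\cdots\times[d_k]$. The letters $C,C_0,c$ denote positive absolute constants, and $C$ may change from line to line.

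The factors range over a family $\calU$, which is one of
$$
\calU_p(Y)=\{u\in\RR^Y:\|u\|_p\le1\},\quad 2\le p\le\infty,\qquad{\rm or}\qquad \calU_\square(Y)=[0,1]^Y.
$$
Put $q=p/(p-1)$, with $q=1$ for $\calU_\infty$ and $\calU_\square$. Each family contains the constants $0$ and $1$ and lies in the unit ball of $\|\cdot\|_2$. It is closed under tensor products, and under multiplication by functions with values in $[0,1]$. We wish to estimate
$$
N(\bA)=\max_{u_j\in\calU([d_j])}\ip{\bA}{u_1\otimes\cdots\otimes u_k}.
$$
For $\calU_2$ this is the usual spectral norm divided by $(d_1\cdots d_k)^{1/2}$. For $\calU_\square$, the normalized cut norm is $\max\{N(\bA),N(-\bA)\}$. For $\calU_\infty$ and a sign tensor, $N(\bA)$ is the bias of the XOR game in which the product of the players' answers should equal $A(x)$. Equivalently, $(1-N(\bA))/2$ is the Hamming distance from $\bA$ to the rank-one sign tensors, also known as direct sums. In all cases
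$$
0\le N(\bA)\le\|\bA\|_2\qquad{\rm and}\qquad |N(\bA)-N(\bB)|\le\|\bA-\bB\|_2 .
$$

To \emph{merge} two modes is to treat their pair of indices as one index. This leaves the entries unchanged, lowers the order by one, and can only increase $N$. Our estimator merges modes, shortens the resulting modes, and samples entries. Only the last step reads $\bA$. In Algorithm~\ref{algo}, $\clip$ denotes the projection of $\RR$ onto $[-1/\delta,1/\delta]$.

\begin{algorithm}[t]
\caption{Norm Estimation via Mode Merging}\label{algo}
\begin{algorithmic}[1]
\State Input: access to the entries of $\bA$, integers $K\le k$, $s$, $n$, and $\delta\in(0,1)$.
\State While there are more than $K$ modes, merge a uniformly random pair of the current modes. Call the result $\bA^{(K)}$.
\State For each mode $j$ of $\bA^{(K)}$, draw independent uniform indices $\xi_{j1},\ldots,\xi_{js}$. Define $\bB$ on $[s]^K$ by $B(t_1,\ldots,t_K)=A^{(K)}(\xi_{1t_1},\ldots,\xi_{Kt_K})$.
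\State Draw independent uniform $z_1,\ldots,z_n\in[s]^K$, and read $B(z_1),\ldots,B(z_n)$.
\State Let $\calG$ be the set of products $u_1\otimes\cdots\otimes u_K$ in which each $u_j\in\calU([s])$ takes values in $(\delta/K)\mathbb Z$. For $\bU\in\calG$, compute
$$\hat\ell(\bU)=\frac1n\sum_{t=1}^n B(z_t)\clip\big(U(z_t)\big).$$
\State Output: $\hat N=\max_{\bU\in\calG}\hat\ell(\bU)$.
\end{algorithmic}
\end{algorithm}

The positions read do not depend on $\bA$. Each is uniformly distributed, but they are strongly dependent, and this is unavoidable. Indeed, fewer than $k-10$ independent positions in $\{0,1\}^k$ are linearly independent over $\mathbb F_2$ with probability at least $0.99$. On such positions a random parity, which has spectral norm one, looks exactly like a random sign tensor, whose norm is near zero. Some bound on the entries is also necessary, since a single large entry cannot be found by sampling.

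\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every family $\calU$ above, every $\eps\in(0,1/2)$, and every tensor $\bA$ with entries in $[-1,1]$. Let $\delta=\eps/20$, and let
\begin{align*}
K&=\min\{k,\lceil C\eps^{-4}\rceil\}, & s&\ge CK^2\eps^{-2}\log(K/\eps), &&\text{if }\calU=\calU_2,\\
K&=\min\{k,\lceil C\eps^{-10}\log^4(1/\eps)\rceil\}, & s&\ge CK^2\eps^{-2q}, &&\text{otherwise.}
\end{align*}
If $n\ge CKs\,\eps^{-2}\log(Ks/\eps)$, then the output of Algorithm~\ref{algo} satisfies
$$|\hat N-N(\bA)|\le\eps$$
with probability at least $2/3$.
\end{theorem}

The smallest admissible $s$ and $n$ give \eqref{eq:spec} and \eqref{eq:cut}. For $2<p<\infty$ they give $n=\tilde O(\min\{k^3\eps^{-6},\eps^{-36}\})$, uniformly in $p$. Taking the median of $O(\log(1/\eta))$ runs lowers the failure probability to $\eta$. Apart from writing down the positions, the computation takes time $\exp(\poly(1/\eps))$, whatever the order and the dimensions. We do not claim that the exponents are optimal.

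The order disappears from Theorem~\ref{thm:main} because of the following inequality, which needs no bound on individual entries.

\begin{theorem}\label{thm:merge}
Let $\bA$ be a tensor of order $k$ with $\|\bA\|_2\le1$, let $1\le K\le k$, and let $\bA^{(K)}$ be as in Algorithm~\ref{algo}. For every family $\calU$ above and every $\theta\in(0,1/2]$,
\begin{equation}\label{eq:merge}
\EE N(\bA^{(K)})\le\max\{N(\bA),\theta\}+\frac{C\log^2(1/\theta)}{\theta^4\sqrt K}.
\end{equation}
If $\calU=\calU_2$, then moreover
\begin{equation}\label{eq:merge2}
\EE N(\bA^{(K)})^4\le N(\bA)^4+8/K.
\end{equation}
\end{theorem}

Inequality \eqref{eq:merge2} is a version, for our merging rule, of the grouping result of \citet{BHN26}. We include a short proof and claim no novelty for it. The new statement is \eqref{eq:merge}.

For fixed $\theta$, the rate $K^{-1/2}$ in \eqref{eq:merge} cannot be improved. Take $\calU_\infty$ and an even $k$ much larger than $K$. On $\{\pm1\}^k$, let $A(x)=1$ if $x_1=1$, and let $A(x)$ be the majority of $x_2,\ldots,x_k$ otherwise. The Fourier coefficients of majority are $O(k^{-1/2})$, so $N(\bA)=1/2+O(k^{-1/2})$. By symmetry, with probability at least $1/2$ the first mode ends in a group of at least $k/(2K)$ modes. On that group use the factor that equals $1$ if $x_1=1$, and the sign of the sum of the remaining coordinates of the group otherwise. Use the factor $1$ on all other groups. The central limit theorem then gives $\EE N(\bA^{(K)})\ge N(\bA)+cK^{-1/2}$. By contrast, \eqref{eq:merge2} bounds the excess by $O(1/K)$ when the norm is bounded below.

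\section{Low Rank Approximation Error via Mode Merging}\label{sec:lowrank}

For $\calU_2$, the squared error of the best rank-one approximation of $\bA$ is $\|\bA\|_2^2-N(\bA)^2$, so Theorem~\ref{thm:main} already estimates it. To allow many components, let $\calC$ be the convex hull of the products $u_1\otimes\cdots\otimes u_k$ with $u_j\in\calU([d_j])$, and put
$$
D(\bA)=\min_{\bG\in\calC}\|\bA-\bG\|_2 .
$$
For $\calU_2$ the set $\calC$ is the unit ball of the normalized nuclear norm, and for $\calU_\square$ it consists of the mixtures of combinatorial boxes. These sets are the usual convex substitutes for low rank. By Maurey's sampling argument \citep{Pis81}, every member of $\calC$ is within $r^{-1/2}$ of a tensor of rank at most $r$.

We estimate $D(\bA)^2$ by changing only the output of Algorithm~\ref{algo}, to
\begin{equation}\label{eq:Fhat}
\hat F=\frac1n\sum_{t=1}^nB(z_t)^2-\max_{\pi}\Big\{2\sum_{\bU\in\calG}\pi(\bU)\hat\ell(\bU)-\Big\|\sum_{\bU\in\calG}\pi(\bU)\bU\Big\|_2^2\Big\},
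\end{equation}
where $\pi$ ranges over probability distributions on $\calG$.

\begin{theorem}\label{thm:dist}
There is an absolute constant $C$ such that the following holds. Let $\calU$, $\eps$, $\bA$, $\delta$ and $K$ be as in Theorem~\ref{thm:main}. If
$$s\ge C(K/\eps)^4\qquad{\rm and}\qquad n\ge CKs\,\eps^{-2}\log(Ks/\eps),$$
then $|\hat F-D(\bA)^2|\le\eps$ with probability at least $2/3$.
\end{theorem}

For $\rho\ge1$, the distance from $\bA$ to $\rho\,\calC$ is $\rho D(\bA/\rho)$. Hence it can be estimated to within $\eps$ from $\poly(\rho/\eps)$ entries. In particular, this many entries suffice to distinguish tensors of normalized nuclear norm at most $\rho$ from tensors that are $\eps$-far from all of them. \citet{BM26} solve this weak membership problem deterministically in time $d^{O_\eps(k)}$, assuming only a bound on the Frobenius norm. Theorem~\ref{thm:dist} shows that when the entries are bounded, a randomized algorithm needs a number of entries independent of both $d$ and $k$.

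\section{Proofs}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Theorem~\ref{thm:merge} controls the merging step. The other two steps are controlled by the following lemmas. Write $\bA_x$ for the slice of $\bA$ with first index $x$. Given independent uniform indices $\xi_1,\ldots,\xi_s$ of the first mode, write $\bA'$ for the tensor with slices $\bA_{\xi_1},\ldots,\bA_{\xi_s}$.

\begin{lemma}\label{lem:slice}
If $\|\bA_x\|_2\le1$ for all $x$, then $\EE|N(\bA')^q-N(\bA)^q|\le8/\sqrt s$. If also $\calU=\calU_2$ and $s\ge2$, then $\EE|N(\bA')-N(\bA)|\le C\sqrt{(\log s)/s}$.
\end{lemma}

\begin{lemma}\label{lem:entry}
Every product of $K$ members of $\calU([s])$ is within $\delta$ of a member of $\calG$ in $\|\cdot\|_2$. If $\bB$ has entries in $[-1,1]$, $\delta\le1/2$ and $n\ge CKs\,\delta^{-2}\log(Ks/\delta)$, then with probability at least $9/10$,
$$
\max_{\bU\in\calG}|\hat\ell(\bU)-\ip{\bB}{\bU}|\le2\delta\qquad{\rm and}\qquad\Big|\frac1n\sum_{t=1}^nB(z_t)^2-\|\bB\|_2^2\Big|\le\delta.
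$$
\end{lemma}

We use repeatedly that $|a-b|\le|a^t-b^t|^{1/t}$ for $a,b\ge0$ and $t\ge1$. With the stated $K$, every tensor $\bM$ of order $k$ with $\|\bM\|_2\le1$ satisfies
\begin{equation}\label{eq:step1}
\EE\big|N(\bM^{(K)})-N(\bM)\big|\le\eps/30 .
\end{equation}
This is trivial if $K=k$. Otherwise it follows from \eqref{eq:merge2} and Jensen's inequality for $\calU_2$, and from \eqref{eq:merge} with $\theta=\eps/60$ for the other families.

Next apply Lemma~\ref{lem:slice} to the $K$ modes of $\bA^{(K)}$ in turn. The entries stay in $[-1,1]$ throughout. Thus $\EE|N(\bB)-N(\bA^{(K)})|$ is at most $(8K/\sqrt s)^{1/q}$ in general, and at most $CK\sqrt{(\log s)/s}$ for $\calU_2$. With the stated $s$, the relevant bound is at most $\eps/30$.

By Markov's inequality, $|N(\bB)-N(\bA)|\le\eps/2$ except with probability $2/15$. By Lemma~\ref{lem:entry}, $|\hat N-N(\bB)|\le3\delta\le\eps/2$ except with probability $1/10$. This proves the theorem. \qed

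\subsection{Proof of Theorem~\ref{thm:merge}}

It suffices to bound the effect of a single merge.

\begin{lemma}\label{lem:one}
Let $\bA$ have order $m\ge2$ and $\|\bA\|_2\le1$. Let $N_{ij}$ be the value of $N$ after modes $i$ and $j$ are merged. For $\theta\in(0,1/2]$,
\begin{equation}\label{eq:one}
\sum_{i<j}\big(N_{ij}-\max\{N(\bA),\theta\}\big)_+\le C\theta^{-4}\log^2(1/\theta)\sqrt m .
\end{equation}
If $\calU=\calU_2$, then $\sum_{i<j}\big(N_{ij}^4-N(\bA)^4\big)\le4$.
\end{lemma}

Indeed, the merged pair is uniform among $\binom m2$ pairs. So the step from $m$ to $m-1$ modes increases $\max\{N,\theta\}$ by at most $C\theta^{-4}\log^2(1/\theta)m^{-3/2}$ in conditional expectation. For $\calU_2$ it increases $N^4$ by at most $8/(m(m-1))$. Summing over $m>K$ gives \eqref{eq:merge} and \eqref{eq:merge2}.

We first treat matrices. For a matrix $\bH$ on $Y\times Z$, let
$$S(\bH)=\max_{\phi\in\calU(Y\times Z)}\ip{\bH}{\phi}$$
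be the value of $N$ after its two modes are merged. It equals $\|\bH\|_q$ for $\calU_p$ and $\EE H_+$ for $\calU_\square$, and it is $1$-Lipschitz for $\|\cdot\|_2$. These formulas give, for any vectors $g$ and $g'$,
\begin{equation}\label{eq:rankone}
S(g\otimes g')-N(g\otimes g')\ \le\
\begin{cases}0,&\calU=\calU_p,\\ \EE g_-\,\EE g'_-,&\calU=\calU_\square .\end{cases}
\end{equation}
The next lemma shows that near a product of members of $\calU$, the gain $S-N$ is of third order.

\begin{lemma}\label{lem:two}
Let $e\in\calU(Y)$ and $f\in\calU(Z)$ be nonzero. Put $\bar e=e/\|e\|_2$, $\bar f=f/\|f\|_2$ and $\kappa=1-\|e\|_2^2\|f\|_2^2$. Write
$$
\bH=h\,\bar e\otimes\bar f+a\otimes\bar f+\bar e\otimes b+\bH_0,\qquad h\in\RR,\quad a\perp\bar e,\quad b\perp\bar f,\quad \bH_0\in\bar e^\perp\otimes\bar f^\perp .
$$
Let $\alpha=\|a\|_2$, $\beta=\|b\|_2$, $\gamma=\|\bH_0\|_2$ and $\sigma^2=\alpha^2+\beta^2+\gamma^2$. If $S(\bH)\ge\theta>0$, then
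$$
S(\bH)-N(\bH)\le C\Big(\sqrt\kappa+\frac\sigma\theta\Big)\Big(\gamma+\frac{\alpha\beta}\theta\Big).
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Suppose first that $\sigma\ge\theta/4$. The matrices $(h\bar e+a)\otimes\bar f$ and $\bar e\otimes(h\bar f+b)$ are within $\beta+\gamma$ and $\alpha+\gamma$ of $\bH$, respectively. Both satisfy $S=N$ by \eqref{eq:rankone}, because $\bar e,\bar f\ge0$ in the case of $\calU_\square$. Hence
$$S(\bH)-N(\bH)\le2(\min\{\alpha,\beta\}+\gamma).$$
Also $\sigma\min\{\alpha,\beta\}\le(\alpha+\beta+\gamma)\min\{\alpha,\beta\}\le2\alpha\beta+\sigma\gamma$, so $\min\{\alpha,\beta\}\le8\alpha\beta/\theta+\gamma$. The claim follows because $1\le4\sigma/\theta$.

Now suppose that $\sigma<\theta/4$. Then $|h|\ge S(h\,\bar e\otimes\bar f)\ge3\theta/4$. For $\calU_\square$ this forces $h>0$. For $\calU_p$ we may assume $h>0$, after changing the sign of $\bH$ if necessary. Set
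$$
g=\bar e+a/h,\qquad g'=\bar f+b/h,\qquad \tilde\bH=h\,g\otimes g',\qquad \bR=\bH-\tilde\bH=\bH_0-a\otimes b/h .
$$
Then $\bR\perp\bar e\otimes\bar f$ and $\|\bR\|_2\le\gamma+\alpha\beta/h$. Since $\beta\le h$, each of $\bH$ and $\tilde\bH$ equals $h\,\bar e\otimes\bar f$ plus an orthogonal term of norm at most $2\sigma$.

Let $\phi$ attain $S(\bH)$, and let the product $\tilde\phi$ attain $N(\tilde\bH)$. Consider either maximizer, and let $t$ be the norm of its component orthogonal to $\bar e\otimes\bar f$. It has norm at most one, and it does at least as well as the admissible choice $e\otimes f$. Therefore
$$
h(1-\kappa)\le h\sqrt{1-\kappa}\le h\sqrt{1-t^2}+2\sigma t\le h(1-t^2/2)+2\sigma t,
$$
which gives $t\le t_0:=\sqrt{2\kappa}+4\sigma/h$. It follows that
$$
S(\bH)=\ip{\tilde\bH+\bR}{\phi}\le S(\tilde\bH)+t_0\|\bR\|_2,\qquad
N(\bH)\ge\ip{\tilde\bH+\bR}{\tilde\phi}\ge N(\tilde\bH)-t_0\|\bR\|_2 .
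$$
The term $2t_0\|\bR\|_2$ obeys the claimed bound. For $\calU_p$ we are done, by \eqref{eq:rankone}.

For $\calU_\square$ it remains to bound $h\,\EE g_-\EE g'_-$. Since $\bar e,\bar f\ge0$, we have $g_-\le|a|/h$ and $g'_-\le|b|/h$. Thus $\EE g_-\le(\alpha/h)\PP(g<0)^{1/2}$ and $\EE g'_-\le\beta/h$. Because $\bar e\ge e$, the event $g<0$ implies that $e<1/2$ or $|a|>h/2$. Because $e\le1$ and $\EE(1-e^2)\le\kappa$, Markov's inequality gives $\PP(g<0)\le4\kappa/3+4\alpha^2/h^2$. Hence
$$h\,\EE g_-\EE g'_-\le2(\sqrt\kappa+\alpha/h)\,\alpha\beta/h,$$
as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
For each pair $i<j$, fix a maximizer for $N_{ij}$,
$$
\Phi^{ij}=\phi^{ij}\otimes w^{ij},\qquad w^{ij}=\bigotimes_{l\ne i,j}u^{ij}_l,
$$
where $\phi^{ij}$ is the factor on the merged mode. Let $\bH^{ij}$ be the matrix obtained by contracting $\bA$ with $w^{ij}$, that is, by averaging $Aw^{ij}$ over all indices other than the $i$th and $j$th. Then
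\begin{equation}\label{eq:reduce}
S(\bH^{ij})=N_{ij}\qquad{\rm and}\qquad N(\bH^{ij})\le N(\bA).
\end{equation}
Call a pair \emph{active} if $N_{ij}>\theta$. Only active pairs contribute to \eqref{eq:one}.

\paragraph*{Choice of reference products.}
We cover the maximizers by a few of them. Covers of this kind are used by \citet{Bak25} to learn product states. Choose a maximal collection of active pairs whose maximizers have mutual inner products at most $\theta^2/2$, and call these pairs centers. If there are $T$ centers, then
$$
T\theta\le\Big\langle\bA,\sum_{\rm centers}\Phi^{ij}\Big\rangle\le(T+T^2\theta^2/2)^{1/2},
$$
so $T\le2/\theta^2$. Assign each active pair to a center whose maximizer has inner product greater than $\theta^2/2$ with its own. This is possible by maximality. A center can be assigned to itself, since $\|\Phi^{ij}\|_2>\theta$ for every active pair.

Fix a center $\{i_0,j_0\}$. Put $e_l=u_l^{i_0j_0}$ for $l\ne i_0,j_0$, and let $e_{i_0}$ and $e_{j_0}$ be the constant $1$. All $e_l$ belong to $\calU$, and $\prod_l\|e_l\|_2>\theta$. From $1-x\le-\log x$ we obtain $\sum_l(1-\|e_l\|_2^2)\le2\log(1/\theta)$. Consequently the numbers $\kappa_{ij}=1-\|e_i\|_2^2\|e_j\|_2^2$ satisfy
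\begin{equation}\label{eq:kappa}
\sum_{i<j}\kappa_{ij}\le2m\log(1/\theta).
\end{equation}

Let $Q_l$ be the orthogonal projection onto $e_l^\perp$, acting on mode $l$. Take a pair $\{i,j\}$ assigned to this center, and write $w=w^{ij}$, $u_l=u_l^{ij}$ and $\omega_l=\|Q_lu_l\|_2^2$. Note that $\omega_l\le1-\ip{u_l}{e_l}^2$. The inner product of the two maximizers is $\prod_{l\notin\{i,j,i_0,j_0\}}\ip{u_l}{e_l}$ times a number of absolute value at most one. Therefore
\begin{equation}\label{eq:omega}
1+\sum_{l\ne i,j}\omega_l\le\Lambda:=3+\log(4/\theta^4).
\end{equation}

\paragraph*{Bounds on the components of $\bH^{ij}$.}
We use the orthogonal decomposition of \citet{ES81}, taken relative to the vectors $e_l$. For $V\subset[m]$, let
$$\bA_{(V)}=\prod_{l\in V}Q_l\prod_{l\notin V}(1-Q_l)\,\bA,$$
and define $w_{(V)}$ in the same way for $V\subset[m]\setminus\{i,j\}$. Put
$$
I_i=\sum_{V\ni i}\frac{\|\bA_{(V)}\|_2^2}{|V|},\qquad I_{ij}=\sum_{V\supset\{i,j\}}\frac{\|\bA_{(V)}\|_2^2}{\binom{|V|}2}.
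$$
These numbers depend only on $\bA$ and the center. Since $\sum_V\|\bA_{(V)}\|_2^2\le1$, we have $\sum_iI_i\le1$ and $\sum_{i<j}I_{ij}\le1$.

Let $J$ be a sum of independent Bernoulli variables with means $\omega_l$, $l\ne i,j$. We have $\|w_{(V)}\|_2^2\le\prod_{l\in V}\omega_l\prod_{l\notin V\cup\{i,j\}}(1-\omega_l)$. So \eqref{eq:omega} gives
$$
\sum_V(|V|+1)\|w_{(V)}\|_2^2\le\EE(J+1)\le\Lambda,\qquad
\sum_V\tbinom{|V|+2}2\|w_{(V)}\|_2^2\le\EE\tbinom{J+2}2\le\Lambda^2 .
$$
The last step uses $\binom{J+2}{2}=\binom J2+2J+1$ and $\EE\binom J2\le(\EE J)^2/2$.

Let $\alpha_{ij},\beta_{ij},\gamma_{ij},\sigma_{ij}$ be the quantities of Lemma~\ref{lem:two} for $\bH^{ij}$, with $e=e_i$ and $f=e_j$. The component $Q_i(1-Q_j)\bH^{ij}$ has norm $\alpha_{ij}$. It is the sum, over $V\subset[m]\setminus\{i,j\}$, of the contractions of $\bA_{(V\cup\{i\})}$ with $w_{(V)}$. By the Cauchy--Schwarz inequality with weights $|V|+1$,
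$$
\alpha_{ij}^2\le\Big(\sum_V\|\bA_{(V\cup\{i\})}\|_2\|w_{(V)}\|_2\Big)^2\le\Lambda I_i .
$$
Likewise $\beta_{ij}^2\le\Lambda I_j$. The same argument for $Q_iQ_j\bH^{ij}$, with weights $\binom{|V|+2}2$, gives $\gamma_{ij}^2\le\Lambda^2I_{ij}$.

\paragraph*{Summation over pairs.}
Sum over the pairs assigned to the fixed center. The preceding bounds and \eqref{eq:kappa} yield
\begin{align*}
\sum\Big(\sqrt{\kappa_{ij}}+\frac{\sigma_{ij}}\theta\Big)^2&\le4m\log(1/\theta)+\frac{2(m\Lambda+\Lambda^2)}{\theta^2}\le\frac{Cm\Lambda^2}{\theta^2},\\
\sum\Big(\gamma_{ij}+\frac{\alpha_{ij}\beta_{ij}}\theta\Big)^2&\le2\Lambda^2+\frac{2\Lambda^2}{\theta^2}\le\frac{C\Lambda^2}{\theta^2}.
\end{align*}
By \eqref{eq:reduce}, Lemma~\ref{lem:two} and the Cauchy--Schwarz inequality, these pairs contribute at most $C\Lambda^2\theta^{-2}\sqrt m$ to $\sum(N_{ij}-N(\bA))$. There are at most $2/\theta^2$ centers, and $\Lambda\le C\log(1/\theta)$. This proves \eqref{eq:one}.

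\paragraph*{The Euclidean case.}
Here we use two copies of $\bA$, as in the product test of \citet{HM13}. Let $\Sigma_l$ act on $\bA\otimes\bA$ by exchanging the two copies of the $l$th index. These operators are commuting self-adjoint involutions. Hence the operators
$$
P_{ij}=\frac{1-\Sigma_i}2\,\frac{1-\Sigma_j}2\prod_{l\ne i,j}\frac{1+\Sigma_l}2,\qquad i<j,
$$
are mutually orthogonal projections. The tensor $w^{ij}\otimes w^{ij}$ has norm at most one and is fixed by every $\Sigma_l$ with $l\ne i,j$. Contracting $P_{ij}(\bA\otimes\bA)$ with it therefore gives $\frac14(1-\Sigma_i)(1-\Sigma_j)(\bH^{ij}\otimes\bH^{ij})$.

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the singular values of $\bH^{ij}$ for the normalized inner products. By \eqref{eq:reduce}, $\sum_t\lambda_t^2=N_{ij}^2$ and $\lambda_1\le N(\bA)$. Computing the squared norm of the contraction, we get
$$
\|P_{ij}(\bA\otimes\bA)\|_2^2\ge\frac12\Big(N_{ij}^4-\sum_t\lambda_t^4\Big)\ge\frac12N_{ij}^2\big(N_{ij}^2-N(\bA)^2\big)\ge\frac14\big(N_{ij}^4-N(\bA)^4\big).
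$$
The left-hand sides sum to at most $\|\bA\|_2^4\le1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dist}}

We use the dual formula
\begin{equation}\label{eq:dual}
D(\bA)^2=\max_{\bM}\big\{2\ip{\bA}{\bM}-\|\bM\|_2^2-2N(\bM)\big\}.
\end{equation}
The inequality $\ge$ follows from $\|\bA-\bG\|_2^2\ge2\ip{\bA-\bG}{\bM}-\|\bM\|_2^2$ for $\bG\in\calC$. Equality holds at $\bM=\bA-\bG^*$, where $\bG^*$ is the projection of $\bA$ onto $\calC$, because then $N(\bM)=\ip{\bM}{\bG^*}$. Since $0\in\calC$, this maximizer has $\|\bM\|_2\le\|\bA\|_2$.

\begin{lemma}\label{lem:sliceD}
If $\bA$ has entries in $[-1,1]$ and $\bA'$ is as in Lemma~\ref{lem:slice}, then
$$\EE|D(\bA')^2-D(\bA)^2|\le Cs^{-1/4}.$$
\end{lemma}

\begin{proof}
Let $\Delta=D(\bA')^2-D(\bA)^2$. Since $\EE|\Delta|=\EE\Delta+2\EE\Delta_-$, it suffices to bound these two terms from above.

\paragraph*{Bound on $\EE\Delta_-$.}
Let $\bM$ be a maximizer in \eqref{eq:dual}, and put $\psi(x)=2\ip{\bA_x}{\bM_x}-\|\bM_x\|_2^2$. If $\|\bM_x\|_2>2$, then $\psi(x)<0$. Setting such slices to zero does not increase $N(\bM)$. We may therefore assume that $\|\bM_x\|_2\le2$ for all $x$, so that $|\psi|\le8$. Let $\bM'$ consist of the sampled slices of $\bM$. Applying \eqref{eq:dual} to $\bA'$ gives
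$$
\Delta\ge\frac1s\sum_{t=1}^s\psi(\xi_t)-\EE\psi-2\big(N(\bM')-N(\bM)\big).
$$
Lemma~\ref{lem:slice} for $\bM/2$ gives $\EE|N(\bM')-N(\bM)|\le2(8/\sqrt s)^{1/q}\le16s^{-1/4}$. Hence $\EE\Delta_-\le Cs^{-1/4}$.

\paragraph*{Bound on $\EE\Delta$.}
For $\calU_\infty$ and $\calU_\square$, the sampled slices of $\bG^*$ form an admissible approximation of $\bA'$, so $\EE\Delta\le0$. Now let $p<\infty$, and put $r=\lceil s^{1/4}\rceil$ and $T=\sqrt s$. Averaging $r$ independent draws from the mixture $\bG^*$ shows that there is a tensor
$$\bG=\frac1r\sum_{l=1}^ru^l\otimes w^l\qquad{\rm with}\qquad\|\bA-\bG\|_2^2\le D(\bA)^2+1/r.$$
Here $u^l\in\calU([d_1])$, and $w^l$ is an admissible product on the other modes. The set $\{x:\max_l|u^l(x)|^p>T\}$ has measure at most $r/T$. Set every $u^l$ to zero on this set. The corresponding slices of $\bG$ vanish, and $\|\bA-\bG\|_2^2$ increases by at most $r/T$.

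Let $\zeta_l=\big(s^{-1}\sum_t|u^l(\xi_t)|^p-1\big)_+$. The variable $|u^l(\xi_1)|^p$ has mean at most $1$ and variance at most $T$, so $\EE\zeta_l\le\sqrt{T/s}$. The sampled vector $(u^l(\xi_t))_{t\le s}$ has $L_p$ norm at most $(1+\zeta_l)^{1/p}$, so it is within $\zeta_l$ of $\calU([s])$ in $\|\cdot\|_2$. Thus $D(\bA')\le\|\bA'-\bG'\|_2+\zeta$, where $\zeta=r^{-1}\sum_l\zeta_l$ and $\bG'$ consists of the sampled slices of $\bG$. Since $D(\bA')\le1$, this implies $D(\bA')^2\le\|\bA'-\bG'\|_2^2+2\zeta$. Taking expectations,
$$
\EE\Delta\le\frac1r+\frac rT+2\sqrt{\frac Ts}\le5s^{-1/4}.\qedhere
$$
\end{proof}

\paragraph*{Completing the proof of Theorem~\ref{thm:dist}.}
Merging modes enlarges $\calC$. Applying \eqref{eq:dual} to $\bA^{(K)}$ with the fixed tensor $\bM=\bA-\bG^*$, we get
$$
0\le D(\bA)^2-D(\bA^{(K)})^2\le2\big(N(\bM^{(K)})-N(\bM)\big).
$$
By \eqref{eq:step1}, the right-hand side has expectation at most $\eps/15$. Lemma~\ref{lem:sliceD}, applied to each mode in turn, gives $\EE|D(\bB)^2-D(\bA^{(K)})^2|\le CKs^{-1/4}\le\eps/30$. So $|D(\bB)^2-D(\bA)^2|\le\eps/2$ except with probability $1/5$.

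On the event of Lemma~\ref{lem:entry}, the estimate \eqref{eq:Fhat} is within $5\delta$ of the squared distance from $\bB$ to the convex hull of $\calG$. This hull is contained in the set $\calC$ associated with $\bB$, and comes within $\delta$ of each of its points. The squared distance is therefore within $4\delta$ of $D(\bB)^2$. Since $9\delta\le\eps/2$ and $1/5+1/10<1/3$, the theorem follows. \qed

\appendix
\section{Technical Lemmas}

\subsection{Proof of Lemma~\ref{lem:slice}}

The argument follows the approach of \citet{RV07} to random submatrices. Let $W$ be the set of admissible products on the modes other than the first. It lies in the unit ball of $\|\cdot\|_2$. Maximizing over the first factor gives
$$
N(\bA)^q=\max_{w\in W}\EE_x\,\varphi(\ip{\bA_x}{w}),\qquad N(\bA')^q=\max_{w\in W}\frac1s\sum_{t=1}^s\varphi(\ip{\bA_{\xi_t}}{w}),
$$
where $\varphi(y)=|y|^q$ for $\calU_p$ and $\varphi(y)=y_+$ for $\calU_\square$. The function $\varphi$ is $2$-Lipschitz on $[-1,1]$ and vanishes at zero.

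Let $\epsilon_t$ be independent random signs. The contraction principle \citep[Theorem~4.12]{LT91} states that $\EE\sup_y|\sum_t\epsilon_t\varphi(y_t)|\le2L\,\EE\sup_y|\sum_t\epsilon_ty_t|$, for $y$ in any bounded set and any $L$-Lipschitz $\varphi$ with $\varphi(0)=0$. Together with symmetrization, it gives
$$
\EE|N(\bA')^q-N(\bA)^q|\le8\,\EE\Big\|\frac1s\sum_{t=1}^s\epsilon_t\bA_{\xi_t}\Big\|_2\le\frac8{\sqrt s}.
$$

For $\calU_2$ we use Theorem~3.1 of \citet{RV07}. Let $y_1,\ldots,y_s$ be independent copies of a random vector $y$ in a Euclidean space, with $\|y\|\le L$ and $\|\EE\,y\otimes y\|_{\rm op}\le1$. The theorem states that
$$
Z:=\Big\|\frac1s\sum_{t=1}^sy_t\otimes y_t-\EE\,y\otimes y\Big\|_{\rm op}\qquad\text{satisfies}\qquad\EE Z\le C_0L\sqrt{\frac{\log s}s},
$$
provided that the right-hand side is less than one.

Put $\eta=2C_0\sqrt{(\log s)/s}$, $\lambda=\max\{N(\bA),\eta\}$ and $\Gamma=\EE_x\,\bA_x\otimes\bA_x$. Take $y=(\Gamma+\lambda^2)^{-1/2}\bA_x$ for a uniform $x$. Then $\|y\|\le1/\lambda$, so $\EE Z\le\eta/(2\lambda)$. For $w\in W$,
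$$
\Big|\frac1s\sum_{t=1}^s\ip{\bA_{\xi_t}}{w}^2-\ip{\Gamma w}{w}\Big|\le Z\ip{(\Gamma+\lambda^2)w}{w}\le2\lambda^2Z .
$$
Hence $\EE|N(\bA')^2-N(\bA)^2|\le\lambda\eta$. If $N(\bA)\ge\eta$, divide by $N(\bA)=\lambda$. Otherwise $\lambda=\eta$, and we take square roots. In both cases $\EE|N(\bA')-N(\bA)|\le\eta$. \qed

\subsection{Proof of Lemma~\ref{lem:entry}}

Round each value of each factor toward zero, to a multiple of $\delta/K$. The factors stay in $\calU([s])$ and move by at most $\delta/K$ in $\|\cdot\|_2$. Their product therefore moves by at most $\delta$. Members of $\calU([s])$ are bounded by $\sqrt s$, so
$$|\calG|\le(1+2K\sqrt s/\delta)^{Ks}.$$

Fix $\bU\in\calG$. Since $|y-\clip(y)|\le\delta y^2/4$ for all real $y$, we have $|\EE\hat\ell(\bU)-\ip{\bB}{\bU}|\le\delta/4$. The summands of $\hat\ell(\bU)$ are independent, are bounded by $1/\delta$, and have variance at most $\|\bU\|_2^2\le1$. By Bernstein's inequality,
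$$
\PP\big(|\hat\ell(\bU)-\EE\hat\ell(\bU)|>\delta\big)\le2e^{-n\delta^2/4}.
$$
By Hoeffding's inequality, the same tail bound holds for the average of the $B(z_t)^2$. A union bound over these $|\calG|+1$ events completes the proof. \qed

\end{document}
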